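\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{DSsplit}{Lemma 3.8 in \cite{DS}}
\newtheorem*{Fred}{Theorem C.8 in \cite{DZ}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{{\bf Q}_Q(\mathbb{R}^n)}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}_2}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\bF}{{\bf F}}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
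\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Discontinuous multiple-valued minimizers]{Discontinuous multiple-valued minimizers of constant coefficient quadratic integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the regularity problem for multiple-valued minimizers of constant coefficient quadratic integrals, which Mattila left open in 1983 for domains of dimension at least three. Continuity fails: we construct a positive definite quadratic form whose unique two-valued minimizer in a three-dimensional ball, for suitable H\"older boundary values, is unbounded. On the other hand, minimizers are analytic on a dense open set in every dimension. We also prove H\"older continuity for the Dirichlet integral with arbitrary uniformly elliptic measurable coefficients.
\end{abstract}

\maketitle

\section*{Introduction}

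The multiple-valued functions of F. J. Almgren, Jr. \cite{Alm} take their values in the space $\QQ$ of unordered $Q$-tuples of points of $\R^n$. They describe, to first order, an area minimizing current close to an $m$-plane of multiplicity $Q$. His regularity theory for currents rests on the following statement (see also \cite{DS}).

\begin{thm*}
A multiple-valued function that minimizes the Dirichlet integral is locally H\"older continuous. Outside a closed set of dimension at most $m-2$ it is locally a sum of analytic sheets.
\end{thm*}

When area is replaced by an anisotropic elliptic integrand, the same linearization leads to
\begin{equation}\label{functional}
\bF(u;\Omega)=\int_\Omega\sum_{i=1}^Q F(Du_i)\,dx,\qquad u=\sum_{i=1}^Q[[u_i]],
\end{equation}
where $F$ is a quadratic form on $\R^{n\times m}$ with constant coefficients. For $Q=1$ the minimizers are analytic. P. Mattila \cite{Mat} proved that minimizers exist for every $Q$ under a natural ellipticity condition. For $m=2$ he showed that they are H\"older continuous, and regular on a dense open set. He left the case $m\geq3$ open.

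The existence theory was extended to general integrands in \cite{DFS}, but the known continuity results for $m\geq 3$ stay close to the isotropic case. J. Goblet and W. Zhu \cite{GZ} proved that Dirichlet $K$-quasiminimizers are H\"older continuous when $K$ is near $1$. This covers (\ref{functional}) when $F$ is near $|\cdot|^2$. Their restriction on $K$ is explained by single-valued examples with discontinuous coefficients, which give no information about (\ref{functional}). Almost minimizers of the $p$-Dirichlet integral are treated in \cite{BDW}. For the Dirichlet integral itself even stationary points are continuous, by \cite{Lin,HS} when $m=2$ and by the recent preprint \cite{Lee} when $m\geq3$.

Our main result shows that Almgren's continuity theorem does not extend to (\ref{functional}).

\begin{thm}\label{main}
For every $\beta>-1/2$ there exist an even integer $n$, a positive definite quadratic form $F$ on $\R^{n\times3}$, a number $s>0$ and a function
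$$u=[[V]]+[[-V]]:\R^3\to{\bf Q}_2(\R^n),\qquad V\not\equiv0,$$
of locally finite Dirichlet integral, with the following properties.
\begin{enumerate}
\item In every ball, $u$ is the unique minimizer of $\bF$ with its boundary values.
\item Identifying $\R^n$ with $\C^{n/2}$, one has $\pm V(\lambda x)=\pm\lambda^{\beta+is}V(x)$ for all $\lambda>0$.
\item $u$ is locally H\"older continuous in $\R^3\setminus\{0\}$, and its sheets are locally analytic outside finitely many rays from the origin.
\end{enumerate}
In particular $u$ is unbounded near the origin if $\beta<0$. It is bounded and has no limit at the origin if $\beta=0$.
\end{thm}

The values $m=3$ and $Q=2$ are the smallest possible, and the example extends to all $m\geq3$ and $Q\geq2$. The range of $\beta$ is optimal, since the energy is infinite for $\beta\leq-1/2$. The dimension $n$ given by the proof is not explicit.

The other half of Mattila's planar theorem does hold in all dimensions. Here $Q$-ellipticity is Mattila's condition, recalled in Definition \ref{defF}.

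\begin{thm}\label{dense}
If $F$ is $Q$-elliptic, every minimizer of $\bF$ is regular on a dense open set.
\end{thm}

The singularity in Theorem \ref{main} is caused by the coupling between the components of $u$. Rough coefficients that treat all components alike are harmless.

\begin{thm}\label{dgn}
Let $a=(a_{jk})$ be a measurable field of symmetric $m\times m$ matrices with $\mathrm{Id}\leq a\leq\Lambda\,\mathrm{Id}$. Every $Q$-valued minimizer of
$$J(u;\Omega)=\int_\Omega\sum_{i,j,k}a_{jk}(x)\,\partial_ju_i\cdot\partial_ku_i\,dx$$
is locally H\"older continuous, with an exponent depending only on $m,n,Q,\Lambda$.
\end{thm}

For $m\geq3$ this was obtained in \cite{GZ} with $\Lambda$ close to $1$.

Theorem \ref{main} is proved in three steps. We first solve $\partial_1^2v+\partial_2^2v+\tau\partial_3^2v=0$, with $\tau$ complex, in a circular cone with zero boundary values. The solution is homogeneous of degree $\beta+is$. We then replace the exterior of the cone by finitely many branch rays. The resulting two-valued solution has no reason to be minimizing, because competitors may move or remove the rays. In the last step we add finitely many components, so that the enlarged function solves a first order system calibrated by a null Lagrangian. This step is the main new point. It works because the Helmholtz decomposition on the branched cover fails only by an operator of finite rank.

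Several ingredients have well-known precedents. Calibration is the reason why holomorphic varieties give Dirichlet minimizers \cite{Alm,Spa}, and \v Sver\'ak and Yan \cite{SY} used null Lagrangians to produce singular minimizers of non-quadratic convex integrals. Irregular solutions caused by measurable complex coefficients, and by conical boundary points, appear in \cite{MNP} and \cite{MN}. That many small obstacles act as a wall is the ``crushed ice'' effect of \cite{RT}. Homogeneous two-valued harmonic functions branched along rays are studied in \cite{TW}. Theorem \ref{dense} uses the usual blow-up method, and Theorem \ref{dgn} combines De Giorgi's iteration with Almgren's induction on $Q$.

The paper is arranged as follows. Section \ref{Pre} fixes the notation. Section \ref{Fmin} contains the proof of Theorem \ref{dense} and a criterion for minimality. Section \ref{odd} develops the linear theory on a fixed double cover, and Section \ref{example} deduces Theorem \ref{main}. Theorem \ref{dgn} is proved in Section \ref{Jmin}.

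\section{Preliminaries}\label{Pre}

We assume $m\geq2$. The open ball with center $x$ and radius $r$ is $U(x,r)$, and $U_r=U(0,r)$. The facts recalled in the next two subsections can be found in \cite{Alm,DS}.

\subsection{The metric space $\QQ$}
The distance between $S=\sum[[S_i]]$ and $T=\sum[[T_i]]$ is $\G(S,T)=\min_\pi(\sum|S_i-T_{\pi(i)}|^2)^{1/2}$, where $\pi$ ranges over permutations. We write $\sep T$ for the least distance between distinct points of $\spt T$, with $\sep T=\infty$ if there is only one point.

There are a bi-Lipschitz embedding $\xi$ of $\QQ$ in a Euclidean space and a Lipschitz retraction $\rho$ onto its image. For $0\leq t\leq 1$ we put
$$I(S,T,t)=\xi^{-1}\circ\rho\big((1-t)\xi(S)+t\,\xi(T)\big).$$
This path joins $S$ to $T$ with speed at most $C\G(S,T)$, and it is Lipschitz in $(S,T)$.

\begin{DSsplit}
For $0<\varepsilon<1$ there is $c=c(\varepsilon,Q)>0$ such that, whenever $\sep T<\infty$, some $S\in\QQ$ satisfies
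$$c\,\diam(\spt T)\leq\sep S<\infty,\qquad \G(S,T)\leq\varepsilon\sep S.$$
\end{DSsplit}

\subsection{The Sobolev space $\Y(\Omega,\QQ)$}
A function $u$ belongs to $\Y$ if $\xi\circ u\in W^{1,2}$. Its boundary values and its precise representative are those of $\xi\circ u$. It has a measurable labelling $u=\sum[[u_i]]$ with approximate differentials $Du_i\in\R^{n\times m}$. We set $|Du|^2=\sum|Du_i|^2$, which is comparable to $|D(\xi\circ u)|^2$, and $\Dir(u;\Omega)=\int_\Omega|Du|^2$.

If $T$ is the image under $\xi^{-1}\circ\rho$ of the mean of $\xi\circ u$ on $U(x,r)$, then
\begin{equation}\label{poincare}
\Big(\fint_{U(x,r)}\G(u,T)^2\Big)^{1/2}\leq Cr\Big(\fint_{U(x,r)}|Du|^q\Big)^{1/q},\qquad q=\frac{2m}{m+2}.
\end{equation}

An outer variation of $u$ is a family $\sum[[u_i+t\psi(x,u_i)]]$, where $\psi$ is smooth and compactly supported in $x$. We call $x$ a \emph{regular point} if $u=\sum_l q_l[[h_l]]$ almost everywhere near $x$, with analytic functions $h_l$ taking pairwise distinct values.

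\subsection{Null Lagrangians}
The following fact is standard.

\begin{lem}\label{null}
Let $N$ be a linear combination of $2\times2$ minors. If $u,v\in\Y(U,\QQ)$ have the same boundary values on a ball $U$, then
$$\int_U\sum_iN(Du_i)=\int_U\sum_iN(Dv_i).$$
\end{lem}

\begin{proof}
The graph of a Lipschitz $Q$-valued function $w$ is a current without interior boundary \cite[Theorem 2.1]{DS2}. Testing it with $\phi(x)\,y^a\,dy^b\wedge\bigwedge_{l\neq j,k}dx^l$, where $\phi\in C_c^\infty$, gives
$$\int\phi\sum_i(\partial_jw_i^a\,\partial_kw_i^b-\partial_kw_i^a\,\partial_jw_i^b)=-\int\sum_iw_i^a(\partial_j\phi\,\partial_kw_i^b-\partial_k\phi\,\partial_jw_i^b).$$
This extends to $w\in\Y$ by Lipschitz truncation \cite[Proposition 4.4]{DS}. Now extend $u$ and $v$ by the same function outside $U$, and take $\phi=1$ on $U$.
\end{proof}

\section{$F$-minimizer}\label{Fmin}

In this section $F$ is a quadratic form on $\R^{n\times m}$, and $F(\cdot,\cdot)$ is its bilinear form. Constants may depend on $F$ and $Q$.

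\begin{definition}\label{defF}
The form $F$ is $Q$-elliptic if there is $c>0$ such that $\bF(u;U)\geq c\Dir(u;U)$ whenever $u$ has boundary values $Q[[0]]$ on a ball $U$. A function $u\in\Y(\Omega,\QQ)$ is an $F$-minimizer if $\bF(u;U)\leq\bF(v;U)$ for every ball $U\subset\subset\Omega$ and every $v$ with the same boundary values on $\partial U$.
\end{definition}

Positive definite forms are $Q$-elliptic. If $F$ is $Q$-elliptic, then testing with $u=Q[[h]]$ gives the Legendre--Hadamard condition. Hence the single-valued weak solutions of
\begin{equation}\label{system}
\int F(Dh,D\eta)=0\qquad\text{for all }\eta\in C_c^\infty
\end{equation}
are analytic and satisfy the usual interior estimates.

\subsection{Regularity}
We assume in this subsection that $F$ is $Q$-elliptic.

\begin{lem}\label{cacc}
If $u$ is an $F$-minimizer in $U_{2r}$ and $T\in\QQ$, then
$$\Dir(u;U_r)\leq Cr^{-2}\int_{U_{2r}}\G(u,T)^2.$$
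Moreover $|Du|\in L^p_{\rm loc}$ for some $p>2$.
\end{lem}

\begin{proof}
First, $\bF(\varphi;U)\geq c\Dir(\varphi;U)$ also holds when $\varphi$ has constant boundary values $T$. Indeed, place in $U_1$ a number of order $j^m$ of disjoint copies of $\varphi$, with the domain shrunk by the factor $1/j$. Extend by $T$ to the rest of $U_1$, and by $\sum[[(2-|x|)T_i]]$ to $U_2$. Apply Definition \ref{defF}, divide by $j^2$ and let $j\to\infty$.

Let $r\leq r_1<r_2<2r$. Take a cutoff $\eta$ equal to $1$ on $U_{r_1}$ and to $0$ outside $U_{r_2}$, with $|D\eta|\leq2/(r_2-r_1)$. Put $\varphi=I(T,u,\eta)$, $\psi=I(u,T,\eta)$ and
$$R=\int_{U_{r_2}\setminus U_{r_1}}\Big(|Du|^2+\frac{\G(u,T)^2}{(r_2-r_1)^2}\Big).$$
Then
$$c\Dir(u;U_{r_1})\leq\bF(\varphi;U_{r_2})\leq\bF(u;U_{r_2})+CR\leq\bF(\psi;U_{r_2})+CR\leq C'R.$$
Hole filling and the iteration lemma \cite[Lemma 6.1]{Giu} give the inequality. Together with (\ref{poincare}) it is a reverse H\"older inequality, and Gehring's lemma \cite[Chapter 6]{Giu} gives the last assertion.
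\end{proof}

Write $E(T,x,r)=\fint_{U(x,r)}\G(u,T)^2$.

\begin{lem}\label{decay}
There are $\varepsilon,\theta\in(0,1/4)$ and $C$ with the following property. Let $k\geq2$ and let $u$ be an $F$-minimizer in $U(x,r)$ with $\card\spt u\leq k$ almost everywhere. Let $T=\sum_{l=1}^kq_l[[p_l]]$, with $q_l\geq1$ and distinct $p_l$. If $E(T,x,r)\leq\varepsilon^2(\sep T)^2$, then some $T'=\sum q_l[[p_l']]$ satisfies
$$|p_l'-p_l|\leq CE(T,x,r)^{1/2},\qquad E(T',x,\theta r)\leq\tfrac14E(T,x,r).$$
\end{lem}

\begin{proof}
We may take $x=0$, $r=1$ and $\sep T=1$. Consider a sequence $u^j,T^j$ as in the statement, with the same $k$ and $q_l$, and with $0<\varepsilon_j^2=E(T^j,0,1)\to0$. It suffices to verify the conclusion along a subsequence, with $C$ and $\theta$ independent of the sequence.

Fix $\chi\in C_c^\infty(\R^n)$ equal to $1$ for $|y|\leq1/4$ and to $0$ for $|y|\geq1/2$. Define the single-valued functions
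$$h_l^j=\frac1{q_l\varepsilon_j}\sum_i\chi(u_i^j-p_l^j)\,(u_i^j-p_l^j).$$
The sum is a Lipschitz function of $u^j$ which vanishes at $T^j$. By Lemma \ref{cacc}, $\Dir(u^j;U_{1/2})\leq C\varepsilon_j^2$, and $h_l^j$ is bounded in $W^{1,2}(U_{1/2})$. Let $h_l$ be a weak limit.

Put $A_j=\{\G(u^j,T^j)<1/4\}$, so that $|U_1\setminus A_j|\leq C\varepsilon_j^2$. On $A_j$ the points of $u^j$ form $k$ disjoint nonempty clusters. As there are at most $k$ distinct points,
\begin{equation}\label{good}
u^j=\sum_lq_l[[p_l^j+\varepsilon_jh_l^j]]\qquad\text{almost everywhere on }A_j.
\end{equation}
For $\eta\in C_c^\infty(U_{1/2},\R^n)$, the outer variation $\psi=\chi(y-p_l^j)\eta(x)$ gives
$$\int\sum_i\chi(u_i^j-p_l^j)\,F(Du_i^j,D\eta)=O\big(\Dir(u^j;U_{1/2})\big)=O(\varepsilon_j^2).$$
On $A_j$ the integrand equals $q_l\varepsilon_jF(Dh_l^j,D\eta)$. By the Cauchy--Schwarz inequality, both expressions have integral $O(\varepsilon_j^2)$ over the complement of $A_j$. Hence $h_l$ solves (\ref{system}), and $|h_l(0)|+\sup_{U_{1/4}}|Dh_l|\leq C_1$ with $C_1=C_1(F,Q)$.

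Take $T'^j=\sum q_l[[p_l^j+\varepsilon_jh_l(0)]]$. The functions $\varepsilon_j^{-1}\G(u^j,T'^j)$ are bounded in $W^{1,2}(U_{1/2})$. Their squares are therefore equi-integrable, and the complement of $A_j$ is negligible in the limit. By (\ref{good}),
$$\limsup_j\varepsilon_j^{-2}E(T'^j,0,\theta)\leq\sum_lq_l\fint_{U_\theta}|h_l-h_l(0)|^2\leq QC_1^2\theta^2.$$
It remains to fix $\theta$ with $QC_1^2\theta^2<1/4$.
\end{proof}

\begin{prop}\label{regpoint}
Let $u$ be an $F$-minimizer with $\card\spt u\leq k$ almost everywhere near $x_0$. If $\card\spt T=k$ and $E(T,x_0,r)\to0$ as $r\to0$, then $x_0$ is a regular point.
\end{prop}

\begin{proof}
If $k=1$, then $u=Q[[h]]$ and $h$ solves (\ref{system}). Let $k\geq2$, fix a small $r$, and put $E_0=2^mE(T,x_0,2r)$. For $x\in U(x_0,r)$ we have $E(T,x,r)\leq E_0$.

Iterating Lemma \ref{decay} from $T^{(0)}=T$ gives points $T^{(j)}$ with
$$E(T^{(j)},x,\theta^jr)\leq4^{-j}E_0,\qquad\G(T^{(j+1)},T^{(j)})\leq C2^{-j}E_0^{1/2}.$$
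The iteration never stops, because $\sep T^{(j)}\geq\frac12\sep T$ when $E_0$ is small. At every Lebesgue point $x$ we obtain $\G(u(x),T)\leq CE_0^{1/2}<\frac14\sep T$.

As in (\ref{good}), $u=\sum q_l[[h_l]]$ in $U(x_0,r)$, where the $h_l\in W^{1,2}$ have separated ranges. Each $h_l$ can be varied alone, so it solves (\ref{system}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
The regular set is open. In a given ball, let $k$ be the essential maximum of $\card\spt u$. This value is taken on a set of positive measure. Proposition \ref{regpoint} applies at almost every point $x_0$ of that set, with $T=u(x_0)$.
\end{proof}

\subsection{Calibration}

\begin{lem}\label{calib}
Let $L$ be a linear map on $\R^{n\times m}$, and let $N$ be a linear combination of $2\times2$ minors which is positive definite on $\ker L$. Then $F=N+\mu|L\cdot|^2$ is positive definite for large $\mu>0$.

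Suppose that $u\in\Y$ satisfies $L(Du_i)=0$ almost everywhere for all $i$. Then $u$ is an $F$-minimizer, and every minimizer with the same boundary values on a ball satisfies the same equations.
\end{lem}

\begin{proof}
The first claim follows from the compactness of the unit sphere of $\R^{n\times m}$. If $v$ has the boundary values of $u$ on $\partial U$, Lemma \ref{null} gives
\[\bF(v;U)=\bF(u;U)+\mu\int_U\sum_i|L(Dv_i)|^2.\qedhere\]
\end{proof}

\section{Odd functions on a branched cover}\label{odd}

In this section $Z\subset S^2$ is a nonempty finite set of even cardinality, and $\Gamma$ is the union of the closed rays from the origin through $Z$. Let $M$ be the connected double cover of $\R^3\setminus\Gamma$ which is nontrivial around every ray.

\begin{definition}
An odd function is a complex-valued function on $M$, or on the part of $M$ above $S^2$, which changes sign under the exchange of the two sheets.
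\end{definition}

Partial derivatives of odd functions are odd. The product of two odd functions is an ordinary function, which we may integrate over $S^2$. All differential equations in this section are meant in the sense of distributions on $M$. The dot product is complex bilinear.

We shall use the analytic Fredholm theorem in the following form.

\begin{Fred}
A holomorphic family of Fredholm operators on a connected open subset of $\C$, if invertible at one point, is invertible outside a discrete set.
\end{Fred}

\subsection{Homogeneous functions}
Let $H(Z)$ be the Hilbert space of odd functions on $S^2\setminus Z$ which are square integrable together with their gradient.

Let $D$ be a small geodesic disc centered at a point of $Z$ and containing no other one, with polar coordinates $(t,\vartheta)$. Odd functions are antiperiodic in $\vartheta$, so $\int|\varphi|^2d\vartheta\leq4\int|\partial_\vartheta\varphi|^2d\vartheta$. Therefore
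\begin{equation}\label{hardy}
\int_Dt^{-2}|\varphi|^2\leq4\int_D|\nabla\varphi|^2.
\end{equation}
It follows that smooth odd functions vanishing near $Z$ are dense in $H(Z)$, and that $H(Z)$ embeds compactly in $L^2$.

For $\alpha\in\C$, let $\HH_\alpha$ and $\LL_\alpha$ consist of the odd functions $|x|^\alpha\varphi(x/|x|)$ with $\varphi\in H(Z)$ and $\varphi\in L^2$ respectively. We identify them with their restrictions to the sphere. Each $\partial_j$ maps $\HH_\alpha$ boundedly into $\LL_{\alpha-1}$, and on the sphere it depends affinely on $\alpha$.

An ordinary smooth function $h$ which is homogeneous of degree $-2$ satisfies $\int_{S^2}\partial_jh=0$. Hence, for $f\in\LL_{\alpha-1}^3$,
\begin{equation}\label{weak}
\dv f=0\quad\Longleftrightarrow\quad\int_{S^2}f\cdot\nabla\psi=0\ \text{ for all }\psi\in\HH_{-1-\alpha}.
\end{equation}

\begin{lem}\label{poisson}
Let $\im\alpha>0$.
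\begin{enumerate}
\item For every $f\in\LL_{\alpha-1}^3$ there is a unique $g\in\HH_\alpha$ with $\Delta g=\dv f$. The map $f\mapsto g$ is bounded and depends holomorphically on $\alpha$.
\item The space $\mathcal P=\{h\in\LL_{\alpha-1}:\Delta h=0\}$ has finite dimension.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{weak}), the equation in (1) asks us to invert
$$-\Delta_{S^2}-\alpha(\alpha+1):H(Z)\to H(Z)^*.$$
This is possible because $-\Delta_{S^2}$ is self-adjoint and nonnegative, while $\alpha(\alpha+1)\notin[0,\infty)$.

Let $h\in\mathcal P$. On the sphere, $\Delta_{S^2}h+\alpha(\alpha-1)h=0$ away from $Z$. By (\ref{hardy}), the Dirichlet problem for this equation has a unique odd solution of finite energy in a fixed small disc $D_z$ around each $z\in Z$. Let $h_z$ be the solution with the boundary values of $h$.

Expand $h-h_z$ in the modes $e^{i\nu\vartheta}$, $\nu\in\frac12+\mathbb Z$. Each coefficient vanishes on $\partial D_z$. It solves a second order equation in $t$ with a regular singular point at $0$ and exponents $\pm|\nu|$. A coefficient of order $t^{|\nu|}$ has finite energy, and so it is zero by uniqueness. A nonzero coefficient therefore behaves like $t^{-|\nu|}$, which is square integrable only for $|\nu|=1/2$.

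Thus $h-h_z$ lies in a space of dimension at most two. If $h=h_z$ for all $z$, then $h\in\HH_{\alpha-1}$, and $h=0$ by (1) applied with $\alpha-1$. Hence $\dim\mathcal P\leq2\card Z$.
\end{proof}

\subsection{A scalar solution}
Write $x=(x',x_3)$ and put
$$P_\tau=\partial_1^2+\partial_2^2+\tau\partial_3^2,\qquad\Sigma=\C\setminus(-\infty,0],\qquad\Omega=S^2\cap\{|x'|<x_3\}.$$
For $\tau\in\Sigma$, the operator $\tau^{-1/2}P_\tau$ has coefficients $\tau^{-1/2},\tau^{-1/2},\tau^{1/2}$. All three have positive real part.

For large $k$ choose a maximal subset of $S^2\setminus\Omega$ whose points are at geodesic distance at least $1/k$ from each other. Remove one point if necessary to make its cardinality even, and call the result $Z_k$.

\begin{prop}\label{scalar}
Let $\beta>-1/2$. There is $s_0>0$ such that, for every $\alpha=\beta+is$ with $s>s_0$, one can find $k$, $\tau\in\Sigma$ and a nonzero $v\in\HH_\alpha$, relative to $Z=Z_k$, with $P_\tau v=0$.
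\end{prop}

\begin{proof}
\emph{Step 1: the Dirichlet problem in the cone.} For $|t|<1$ let
$$\Phi_\alpha(t)=\sum_{j=0}^\infty\frac{\alpha(\alpha-1)\cdots(\alpha-2j+1)}{(j!)^2}\Big(-\frac t4\Big)^j.$$
Since $(\partial_1^2+\partial_2^2)|x'|^{2j}=4j^2|x'|^{2j-2}$, the function
$$v_\tau=x_3^\alpha\,\Phi_\alpha\big(\tau|x'|^2/x_3^2\big)=\sum_j\frac{(-\tau/4)^j}{(j!)^2}\,|x'|^{2j}\,\partial_3^{2j}x_3^\alpha$$
solves $P_\tau v_\tau=0$ where $x_3>0$ and $|\tau||x'|^2<x_3^2$.

As $|\alpha|\to\infty$, $\Phi_\alpha(t/\alpha^2)$ converges locally uniformly on $\C$ to the Bessel function $J_0(\sqrt t)$. Indeed the terms converge. For $|t|\leq R$ and $|\alpha|\geq b>\sqrt R$ they are dominated by $(R/4)^j(j!)^{-2}\prod_{l<2j}(1+l/b)$, which is summable. By Hurwitz's theorem, if $s$ is large then $\Phi_\alpha$ has a zero $\tau_0$ with $0<|\tau_0|<1$.

This zero is not negative. To see it, write the wave equation $P_{-1}v_{-1}=0$ in hyperbolic coordinates. It says that $y(t)=(\cosh t)^\alpha\Phi_\alpha(-\tanh^2t)$ satisfies
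$$(y'\sinh t)'=\alpha(\alpha+1)\,y\sinh t.$$
If $y(t_0)=0$ for some $t_0>0$, multiplying by $\bar y$ and integrating over $(0,t_0)$ shows that $\alpha(\alpha+1)$ is real. But its imaginary part is $s(2\beta+1)\neq0$.

Thus $\tau_0\in\Sigma$. The restriction of $v_{\tau_0}$ to $\Omega$ is a nonzero element of $H_0=W^{1,2}_0(\Omega)$.

\emph{Step 2: the operators.} Extend $\varphi$ and $\psi$ from the sphere with degrees $\alpha$ and $-1-\alpha$ respectively, and set
$$b_\tau(\varphi,\psi)=\int_{S^2}\big(\partial_1\varphi\,\partial_1\psi+\partial_2\varphi\,\partial_2\psi+\tau\,\partial_3\varphi\,\partial_3\psi\big).$$
This form defines operators $B_\tau^k:H(Z_k)\to H(Z_k)^*$ and $B_\tau^0:H_0\to H_0^*$. With constants independent of $k$ and locally uniform in $\tau\in\Sigma$,
\begin{equation}\label{garding}
\re\big(\tau^{-1/2}b_\tau(\varphi,\bar\varphi)\big)\geq c\|\varphi\|_{W^{1,2}}^2-C\|\varphi\|_{L^2}^2.
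\end{equation}
So all these operators are Fredholm of index zero.

The operator $B_1^0$ is invertible, as in Lemma \ref{poisson}, while $B^0_{\tau_0}$ is not. Hence there is a closed disc $\Theta\subset\Sigma$, centered at $\tau_0$, such that $B_\tau^0$ is invertible for $\tau\in\partial\Theta$. There is also a nonzero $\psi_0\in H_0$ with
\begin{equation}\label{coker}
b_{\tau_0}(\varphi,\psi_0)=0\qquad\text{for all }\varphi\in H_0.
\end{equation}
The cover is trivial above $\Omega$. Choosing a sheet and extending by zero, we regard $H_0$ as a subspace of each $H(Z_k)$.

\emph{Step 3: compactness.} Let $\varphi_k\in H(Z_k)$ have bounded norms, with $k\to\infty$. We claim that, along a subsequence, $\varphi_k\to0$ in $L^2(S^2\setminus\Omega)$, and $\varphi_k|_\Omega$ converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $\varphi\in H_0$.

The ordinary functions $|\varphi_k|$ are bounded in $W^{1,2}(S^2)$. So they converge in $L^2$, along a subsequence, to some $g\in W^{1,2}(S^2)$. The open discs of radius $1/k$ around the points of the maximal set cover $S^2\setminus\Omega$ with bounded overlap. With at most one exception, each of them meets $Z_k$ exactly at its center, and then (\ref{hardy}) gives
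$$\int_D|\varphi_k|^2\leq4k^{-2}\int_D|\nabla\varphi_k|^2.$$
The area of the exceptional disc tends to zero. Hence $g=0$ outside $\Omega$. A weak limit $\varphi$ of $\varphi_k|_\Omega$ satisfies $|\varphi|=g$, so its trace vanishes. This proves the claim.

\emph{Step 4: conclusion.} There is $C$ such that, for all large $k$,
\begin{equation}\label{unif}
\|\varphi\|_{H(Z_k)}\leq C\|B_\tau^k\varphi\|\qquad\text{for }\tau\in\partial\Theta,\ \varphi\in H(Z_k).
\end{equation}
Otherwise, along a subsequence, we find $\tau_k\to\tau\in\partial\Theta$ and $\varphi_k$ of norm one with $\|B_{\tau_k}^k\varphi_k\|\to0$. The limit $\varphi$ of Step 3 satisfies $B_\tau^0\varphi=0$, so $\varphi=0$. Then $\|\varphi_k\|_{L^2}\to0$, which contradicts (\ref{garding}).

Suppose that, for infinitely many $k$, the operator $B_\tau^k$ is invertible for every $\tau\in\Theta$. By (\ref{unif}) and the maximum principle, $\|(B_{\tau_0}^k)^{-1}\|\leq C$. Hence the solutions $\varphi_k$ of
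$$b_{\tau_0}(\varphi_k,\psi)=\int_\Omega\bar\psi_0\,\psi\qquad\text{for all }\psi\in H(Z_k)$$
are bounded. Take $\psi=\psi_0$ and pass to the limit by Step 3. We obtain $\varphi\in H_0$ with $b_{\tau_0}(\varphi,\psi_0)=\|\psi_0\|_{L^2}^2>0$, contrary to (\ref{coker}).

So for large $k$ some $B_\tau^k$, with $\tau\in\Theta$, is not invertible. Its index is zero, so it has a kernel. By (\ref{weak}) this is the assertion.
\end{proof}

\subsection{Vector potentials}
We return to an arbitrary $Z$, with $\im\alpha>0$. Given $\sigma\in\LL_{\alpha-1}^3$, use Lemma \ref{poisson} to define $W\sigma\in\HH_\alpha^3$ and $G\sigma\in\HH_\alpha$ by
$$-\Delta W\sigma=\curl\sigma,\qquad\Delta G\sigma=\dv\sigma.$$
Put
$$R\sigma=\curl W\sigma+\nabla G\sigma.$$
Without branching, the Helmholtz decomposition would say that $R$ is the identity. Here we have the following substitute.

\begin{lem}\label{helm}
There is a countable set $E(Z)$ such that, if $\im\alpha>0$ and $\alpha\notin E(Z)$, then $R$ is invertible on $\LL_{\alpha-1}^3$ and $R^{-1}$ is a polynomial in $R$.
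\end{lem}

\begin{proof}
We have $\Delta R\sigma=-\curl\curl\sigma+\nabla\dv\sigma=\Delta\sigma$. Thus $R-\mathrm{Id}$ takes its values in $\mathcal P^3$ and has finite rank. In particular $R$ is Fredholm of index zero and satisfies a nontrivial polynomial equation. Whenever it is invertible, its inverse is therefore a polynomial in $R$.

As an operator on the sphere, $R$ is holomorphic in $\alpha$ in the upper half-plane. By the analytic Fredholm theorem it suffices to prove injectivity when $\re\alpha=-1/2$.

In that case $\bar\alpha=-1-\alpha$, so $\overline{W\sigma}$ and $\overline{G\sigma}$ are admissible test functions in (\ref{weak}). Using them in the equations for $W\sigma$ and $G\sigma$, we get
$$\int_{S^2}\sigma\cdot\overline{R\sigma}=\int_{S^2}\big(|DW\sigma|^2+|\nabla G\sigma|^2\big).$$
If $R\sigma=0$, it follows that $\curl\sigma=0$ and $\dv\sigma=0$. By homogeneity $\sigma=\nabla g$ with $g=x\cdot\sigma/\alpha$. Then $g\in\HH_\alpha$ is harmonic, so $g=0$ by Lemma \ref{poisson}.
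\end{proof}

\begin{definition}
A finite family $v=(v_1,\dots,v_d)\in\HH_\alpha^d$ is elliptic if there is a linear map $A$ of $(\C^3)^d$ into itself such that
$$\re\sum_i\bar p_i\cdot(Ap)_i>0\ \text{ for }p\neq0,\qquad\dv(ADv)_i=0\ \text{ for }i=1,\dots,d.$$
\end{definition}

The next statement closes a second order system into a first order one.

\begin{prop}\label{complete}
Let $\im\alpha>0$ and $\alpha\notin E(Z)$, and suppose that a nonzero elliptic family exists. Then there are a nonzero elliptic family $v\in\HH_\alpha^d$ with coefficient map $A$, vector fields $w_1,\dots,w_d\in\HH_\alpha^3$, and a linear map $B:(\C^3)^d\to\C^d$, such that
\begin{equation}\label{first}
\curl w_i=(ADv)_i,\qquad\dv w_i=(BDv)_i\qquad(i=1,\dots,d).
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal S\subset\LL_{\alpha-1}$ be the linear span of the first derivatives of all members of all elliptic families. Two elliptic families, put side by side, form an elliptic family. So any finite subset of $\mathcal S$ lies in the span of the derivatives of a single family.

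We first show that
\begin{equation}\label{closed}
f\in\mathcal S^3,\quad g\in\HH_\alpha,\quad\Delta g=\dv f\quad\Longrightarrow\quad\nabla g\in\mathcal S^3.
\end{equation}
Write $f=KDv$, where $v$ is elliptic with coefficient map $A$ and $K$ is a constant linear map. The family $(v,\varepsilon g)$ solves the system with coefficient map $(p,p')\mapsto(Ap,\,p'-\varepsilon Kp)$. This map is positive for small $\varepsilon>0$, which proves (\ref{closed}).

Consequently, if $\sigma\in\mathcal S^3$, all first derivatives of $W\sigma$ and $G\sigma$ belong to $\mathcal S$. So $R$ preserves $\mathcal S^3$, and by Lemma \ref{helm} so does $R^{-1}$.

Now let $\sigma\in\mathcal S^3$ be divergence free. Put $\sigma'=R^{-1}\sigma\in\mathcal S^3$ and $w=W\sigma'$. Taking the divergence of
$$\sigma=\curl w+\nabla G\sigma'$$
gives $\Delta G\sigma'=0$, so $G\sigma'=0$. Also $\Delta\dv w=-\dv\curl\sigma'=0$. Therefore
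\begin{equation}\label{potential}
w\in\HH_\alpha^3,\qquad\curl w=\sigma,\qquad\dv w\in\mathcal S\cap\mathcal P.
\end{equation}

The space $\mathcal S\cap\mathcal P$ has finite dimension and does not depend on $\sigma$. We can thus choose a nonzero elliptic family $v$ whose first derivatives span a space containing $\mathcal S\cap\mathcal P$. Apply (\ref{potential}) to each of its fluxes $\sigma=(ADv)_i$, which are divergence free elements of $\mathcal S^3$. The resulting fields $w_i$ satisfy (\ref{first}).
\end{proof}

\section{Discontinuous $F$-minimizer}\label{example}

In this section we fix $\beta>-1/2$ and prove Theorem \ref{main}.

\subsection{Construction}
The set $\bigcup_kE(Z_k)$ is countable. Choose $\alpha=\beta+is$ outside it, with $s>s_0$. Proposition \ref{scalar} gives $Z=Z_k$ and a nonzero solution of $\tau^{-1/2}P_\tau v=0$. This solution is an elliptic family with one member.

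Let $v,w_i,A,B$ be given by Proposition \ref{complete}. Put
$$V=(v,w_1,\dots,w_d):M\to\C^{4d}=\R^n,\qquad n=8d.$$
Since $V$ is odd, $u=[[V]]+[[-V]]$ is well defined on $\R^3\setminus\Gamma$. It satisfies assertion (2).

We check that $u\in\Y$ in every ball. Approximate $V|_{S^2}$ in $H(Z)$ by smooth functions vanishing near $Z$, extend with degree $\alpha$, and cut off radially near the origin. The corresponding two-valued functions are locally Lipschitz on $\R^3$ and converge to $u$ in $L^2_{\rm loc}$. Their energies are locally bounded, because $\int_0^1r^{2\beta}dr<\infty$.

Write a real $n\times3$ matrix as $(p,q)$, where $p_i\in\C^3$ stands for $\nabla v_i$ and $q_i\in\C^{3\times3}$ stands for $Dw_i$. Let $\curl q_i$ be the linear expression for which $\curl Dw_i$ is the curl of $w_i$. Define
\begin{align*}
L(p,q)&=\big(\curl q_i-(Ap)_i,\ \tr q_i-(Bp)_i\big)_{i=1,\dots,d},\\
N_1(p,q)&=\re\sum_i\bar p_i\cdot\curl q_i,\\
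N_2(p,q)&=\sum_i\big(|q_i|^2-|\curl q_i|^2-|\tr q_i|^2\big)\\
&=\re\sum_{i,j,l}\Big((q_i)_{jl}\overline{(q_i)_{lj}}-(q_i)_{jj}\overline{(q_i)_{ll}}\Big).
\end{align*}
Separating real and imaginary parts, one sees that $N_1$ and $N_2$ are linear combinations of $2\times2$ minors of the real matrix $(p,q)$. On $\ker L$,
$$N_1=\re\sum_i\bar p_i\cdot(Ap)_i\geq c|p|^2,\qquad N_2\geq|q|^2-C|p|^2.$$
Hence $N=\kappa N_1+N_2$ is positive definite on $\ker L$ for large $\kappa$.

By (\ref{first}), $L(\pm DV)=0$. Lemma \ref{calib} now provides a positive definite form $F=N+\mu|L\cdot|^2$ for which $u$ is a minimizer in every ball.

Away from $\Gamma$, each local branch of $V$ solves (\ref{system}), so it is analytic. By Lemma \ref{cacc}, $|Du|\in L^p_{\rm loc}$ for some $p>2$. Homogeneity then gives $\xi\circ u|_{S^2}\in W^{1,p}(S^2)$. Therefore $u$ is H\"older continuous on $S^2$, and locally on $\R^3\setminus\{0\}$. This is assertion (3).

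The statements about $\beta<0$ and $\beta=0$ follow from (2) and (3), since $V\not\equiv0$ and $s\neq0$.

\subsection{Uniqueness}
We first observe that the zeros of $V$ lie on countably many curves. The cover $M$ is connected, so $V$ vanishes to finite order at each zero $x\notin\Gamma$. Some derivative $V'=\partial^\gamma V$ then satisfies $V'(x)=0$ and $0\neq DV'(x)\in\ker L$. The form $N$ vanishes on matrices of rank one, so $DV'(x)$ has rank at least two. Thus $x$ belongs to the part of $\{V'=0\}$ where $DV'$ has rank at least two, and this part is covered by countably many curves.

Let $u'$ minimize $\bF$ in a ball $U$, with the boundary values of $u$. Extend it by $u$ outside $U$. By Lemma \ref{calib}, $L(Du_i')=0$ almost everywhere, and $u'$ is an $F$-minimizer in $\R^3$.

Take the precise representative of $u'$. Almost every line $\ell$ parallel to the first axis has the following properties (see \cite[Sections 4.8 and 4.9]{EG}):
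\begin{itemize}
\item[-] $\ell$ misses $\Gamma$ and the zeros of $V$;
\item[-] $u'$ is continuous along $\ell$;
\item[-] $\fint_{U(x,r)}\G(u',u'(x))^2\to0$ as $r\to0$, for every $x\in\ell$.
\end{itemize}
Consider the set of points of $\ell$ which have a neighborhood in $\R^3$ where $u'=u$. It is nonempty and open in $\ell$.

At a limit point $x$ of this set, $u'(x)=u(x)$ consists of two distinct points. By Proposition \ref{regpoint} with $k=2$, the function $u'$ has two analytic sheets in a small ball around $x$. They agree with $\pm V$ on an open subset of that ball, and hence on all of it. So the set is also closed, and it is the whole of $\ell$.

Therefore $u'=u$ almost everywhere. This completes the proof of Theorem \ref{main}.\qed

\subsection{Application}

\begin{cor}
Let $m\geq3$, $Q\geq2$ and $p>2$. For some $n$ there are a positive definite quadratic form on $\R^{n\times m}$ and a $Q$-valued minimizer $\tilde u$ on $\R^m$ which is unbounded near every point of an $(m-3)$-dimensional subspace, and for which $|D\tilde u|\notin L^p_{\rm loc}$.
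\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $-1/2<\beta<0$ and $p(1-\beta)\geq3$. Since $|Du|$ is homogeneous of degree $\beta-1$, it is not in $L^p$ near the origin. Put
$$\tilde u(x)=u(x_1,x_2,x_3)+(Q-2)[[0]].$$
Lemma \ref{calib} applies with the same $N$, once the last $m-3$ columns of the matrix are added to the components of $L$.
\end{proof}

Thus no exponent $p>2$ in Lemma \ref{cacc} is valid for all $F$. The restriction on $K$ in the quasiminimizer theorem of \cite{GZ} cannot be removed, even for minimizers of constant coefficient integrals. We do not know the least $n$ for which a discontinuous minimizer exists, nor whether the singular set in Theorem \ref{dense} always has measure zero.

\section{$J$-minimizer}\label{Jmin}

In this section $J$ is the integral of Theorem \ref{dgn}, $e(u)$ is its integrand, and $|\zeta|_a^2=a\zeta\cdot\zeta$. Minimizers are defined as in Definition \ref{defF}. Constants depend only on $m,n,Q,\Lambda$. For $m=2$ the theorem is contained in the quasiminimizer result of \cite{GZ}, so we assume $m\geq3$.

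\subsection{Separation of the sheets}
Fix $T\in\QQ$. If $\G(S,T)<\frac12\sep T$, write $S=\sum[[T_i+y_i]]$ with $\sum|y_i|^2=\G(S,T)^2$. For $0\leq t\leq1$ put $S^t=\sum[[T_i+ty_i]]$.

Let $w=\G(u,T)$, and let $g$ be a function with values in $[0,1]$. Where $w<\frac12\sep T$ we have $w\,\partial_jw=\sum y_i\cdot\partial_ju_i$. The chain rule then gives
\begin{equation}\label{polar}
\begin{aligned}
e(u^g)&=g^2\big(e(u)-|Dw|_a^2\big)+|D(gw)|_a^2\\
&\leq e(u)-|Dw|_a^2+|D(gw)|_a^2,
\end{aligned}
\end{equation}
because $|Dw|_a^2\leq e(u)$.

\begin{lem}\label{separate}
There is $\varepsilon\in(0,1)$ such that, if $u$ is a $J$-minimizer in $U_{2r}$, $\sep T<\infty$ and $\fint_{U_{2r}}\G(u,T)^2\leq\varepsilon^2(\sep T)^2$, then $\G(u,T)\leq\frac1{10}\sep T$ almost everywhere in $U_r$.
\end{lem}

\begin{proof}
Normalize $r=1$ and $\sep T=1$, and let $\frac1{20}\leq\kappa\leq\frac1{10}$. Writing $d=\G(S,T)$, we define for $0\leq t\leq1$
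$$\Psi(S,t)=\begin{cases}
S&\text{if }d\leq\kappa,\\
S^{\,1-3t(d-\kappa)/(2d)}&\text{if }\kappa\leq d\leq3\kappa,\\
S^{\,1-t}&\text{if }3\kappa\leq d\leq\frac3{10},\\
I\big(S^{\,1-t},I(S,T,t),10d-3\big)&\text{if }\frac3{10}\leq d\leq\frac4{10},\\
I(S,T,t)&\text{if }d\geq\frac4{10}.
\end{cases}$$
This map is Lipschitz in $S$, and its speed in $t$ is at most $Cd$. Moreover $\Psi(S,0)=S$, and $\Psi(S,1)=T$ for $d\geq3\kappa$.

Let $1\leq r_1<r_2<2$, take $\eta$ as in Lemma \ref{cacc}, and compare $u$ with $v=\Psi(u,\eta)$. Where $w\leq\kappa$ nothing changes.

Where $\kappa<w\leq3\kappa$, we use (\ref{polar}) with $gw=w-\frac32\eta(w-\kappa)$. It bounds $e(v)-e(u)$ by $-\frac34|Dw|_a^2$ in $U_{r_1}$, and by $C(|Dw|_a^2+(w-\kappa)^2|D\eta|^2)$ in the annulus.

Where $w>3\kappa$, we have $e(v)=0$ in $U_{r_1}$, and $e(v)\leq C(e(u)+(w-\kappa)^2|D\eta|^2)$ in the annulus.

Let $\nu$ be the measure with density $|Dw|_a^2$ on $\{\kappa<w\leq3\kappa\}$, density $e(u)$ on $\{w>3\kappa\}$, and density zero elsewhere. Minimality gives
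$$\nu(U_{r_1})\leq C\nu(U_{r_2}\setminus U_{r_1})+\frac C{(r_2-r_1)^2}\int_{U_{r_2}}(w-\kappa)_+^2.$$
By hole filling and \cite[Lemma 6.1]{Giu},
$$\int_{U_{r_1}}|D(w-\kappa)_+|^2\leq\frac C{(r_2-r_1)^2}\int_{U_{r_2}}(w-\kappa)_+^2.$$
De Giorgi's iteration \cite[Chapter 7]{Giu}, with the levels $\kappa_j=\frac1{10}-\frac1{20}2^{-j}$, now shows that $w\leq\frac1{10}$ in $U_1$ if $\|w\|_{L^2(U_2)}$ is small.
\end{proof}

Under the conclusion of the lemma, $u$ is in $U_r$ a sum of functions with fewer than $Q$ values. Each of them is a $J$-minimizer, since it can be replaced alone. We then say that $u$ \emph{splits} in $U_r$.

\subsection{Regularity}

\begin{proof}[Proof of Theorem \ref{dgn}]
For $p\in\R^n$ let $w_p=\G(u,Q[[p]])$, and let $0\leq\phi\in C_c^\infty$. Apply (\ref{polar}) with $T=Q[[p]]$ and $gw_p=(w_p-t\phi)_+$, for $t>0$. Minimality gives $\int|Dw_p|_a^2\leq\int|D(w_p-t\phi)|_a^2$. So $w_p$ is a subsolution of $\dv(aD\,\cdot)=0$, and
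\begin{equation}\label{sup}
\esssup_{U_{r/2}}w_p^2\leq C\fint_{U_r}w_p^2.
\end{equation}
The outer variation $\phi(x)(y-p)$ gives $\dv(aDw_p^2)=2e(u)$.

Put $h(r)=\min_p\esssup_{U_r}w_p$. We claim that there is $\delta>0$ such that, for $U_R\subset\subset\Omega$,
\begin{equation}\label{alt}
h(R/8)\leq(1-\delta)h(R)\qquad\text{or}\qquad u\text{ splits in }U_{R/8}.
\end{equation}
Normalize $R=4$ and $h(4)=1$, with the minimum attained at $p$. Suppose that $h(1/2)>1-\delta$.

The function $1-w_p^2$ is a nonnegative supersolution in $U_4$ with source $2e(u)$. The Green function of $U_4$ is bounded below on $U_1\times U_1$ by a positive constant \cite{LSW}. Hence
$$\int_{U_1}e(u)\leq C\big(1-\esssup_{U_1}w_p^2\big)\leq C\delta.$$
By (\ref{poincare}), some $T$ satisfies $\fint_{U_1}\G(u,T)^2\leq C\delta$. Applying (\ref{sup}) with a point of $\spt T$ in place of $p$, we find
$$1-\delta<h(1/2)\leq C\big(\sqrt\delta+\diam(\spt T)\big).$$
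For small $\delta$, this bounds $\diam(\spt T)$ below by a positive constant. Lemma 3.8 in \cite{DS} provides $S$ with $c\leq\sep S<\infty$ and $\G(S,T)\leq\frac\varepsilon2\sep S$. If $\delta$ is small enough, Lemma \ref{separate} applies to $S$, and $u$ splits in $U_{1/2}$. This proves (\ref{alt}).

We finally show, by induction on $Q$, that for some $\gamma>0$
\begin{equation}\label{osc}
\operatorname*{osc}_{U_r}u\leq C(r/R)^\gamma h(R)\qquad(0<r\leq R).
\end{equation}
For $Q=1$ this is the De Giorgi--Nash theorem. For $Q>1$, apply (\ref{alt}) at the radii $8^{-j}R$. Let $R'$ be the first of these radii at which $u$ splits, with $R'=0$ if there is none.

For $r\geq R'$ we get $h(r)\leq C(r/R)^{\gamma_0}h(R)$, where $8^{-\gamma_0}=1-\delta$. This gives (\ref{osc}) in that range. For $r<R'$ we apply the induction hypothesis in $U_{R'}$ to each summand, whose function $h$ is at most that of $u$. Thus (\ref{osc}) holds with $\gamma$ the least of $\gamma_0$ and the previous exponents. The center was arbitrary, so (\ref{sup}) and (\ref{osc}) prove the theorem.
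\end{proof}

\end{document}
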